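\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dK}{d_{\mathrm{K}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\su}{\mathsf{u}}

\begin{document}

\title{Sharp Kolmogorov error bounds for variance-gamma approximation and for degenerate $U$-statistics of low rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A degenerate $U$-statistic of order two whose kernel has $d$ non-zero eigenvalues converges in law to a quadratic form in $d$ normal variables. The variance-gamma distributions with integer shape parameter are among these limits. For large $d$, the optimal rate in the Kolmogorov metric is known to be $n^{-1}$. In this paper, we find the optimal rate for every $d$, up to one logarithm when $d=4$. With four moments and no smoothness assumption, the error is $O(n^{-d/4})$ for $d\leq3$, $O(n^{-1}\log^2n)$ for $d=4$, and $O(n^{-1})$ for $d\geq5$. For $d\leq3$, this order is attained by every kernel whose diagonal is not an affine function of its eigenfunctions. The upper bounds follow from a Lyapunov-type inequality for independent, not necessarily identically distributed, summands. Its proof uses a moment estimate on the space of lattices at the critical exponent. We also obtain Kolmogorov error bounds for the $D_2^*$ statistic of sequence comparison, for every alphabet and word length.
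\end{abstract}

\noindent{\bf AMS 2020 Subject Classification:} Primary 60F05; 62E17. Secondary 11P21.

\section{Introduction}

\subsection{Overview of Kolmogorov error bounds for quadratic statistics}

Let $Q$ be a non-degenerate quadratic form on $\R^d$ and let $Z$ be a standard normal vector. The possible laws of $Q(Z)$ include the chi-square distributions and the variance-gamma (VG) distributions with integer shape parameter. They are the limits of statistics of the form
\begin{equation}\label{W}
W=Q(S)+H,\qquad S=\sum_j\xi_j,\qquad H=\sum_j\eta_j,
\end{equation}
where the finitely many pairs $(\xi_j,\eta_j)\in\R^d\times\R$ are independent, $S$ is nearly normal and $H$ is small. Up to centring, every degenerate $U$-statistic of order two and rank $d$ has this form, with $H$ accounting for the omitted diagonal terms. We measure the error by the Kolmogorov distance $\dK(X,Y)=\sup_x|\mathbb{P}(X\leq x)-\mathbb{P}(Y\leq x)|$.

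Stein's method for VG approximation was developed by Gaunt \cite{g14}, who extended it to the Kolmogorov metric in \cite{g20,g22}. A motivating example is the $D_2$ statistic, which counts word matches between two random sequences \cite{lippert,reinert}. For binary sequences and words of length one, $D_2$ reduces to a product of two sums. Section 5.3 of \cite{g20} gives a bound of order $n^{-1/3}\log n$ for such products and conjectures that the optimal order is $n^{-1/2}$. This is an instance of a general question: how does the rate of convergence of (\ref{W}) depend on the rank $d$?

The answer is known for large rank. For $n$ i.i.d.\ summands and $H=0$, Esseen \cite{esseen} proved the bound $O(n^{-d/(d+1)})$ for centred balls. Bentkus and G\"otze obtained the optimal order $n^{-1}$ for $d\geq9$, first for quadratic forms \cite{bg97} and then for $U$-statistics \cite{bg99}. G\"otze and Zaitsev \cite{gz} reached $d\geq5$ for quadratic forms; see \cite{nssu} for recent work on the dependence on the covariance. They point out that the order $n^{-1}$ fails for $d=4$, and that the precise rates for $2\leq d\leq4$ are open. For $U$-statistics with few eigenvalues, the bounds we know of are much weaker. An example is the $O(n^{-1/12})$ bound of \cite{yan}; see also \cite{ck}. That exponent cannot be improved if the distribution may vary with $n$ \cite{hao}, but this does not determine the rate for a fixed kernel.

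\subsection{Summary of results and outline of the paper}

Our main result (Theorem \ref{main}) is the following. If the pairs in (\ref{W}) are centred and $\mathrm{Cov}(S)=I$, then
\[
\dK(W,Q(Z))\leq C_Q\,\rho_d(L),\qquad L=\sum_j\big(\E|\xi_j|^4+\E\eta_j^2\big),
\]
where
\begin{equation}\label{rate}
\rho_d(L)=\begin{cases}L^{d/4},& d=1,2,3,\\ L\log^2(2+1/L),& d=4,\\ L,& d\geq5.\end{cases}
\end{equation}
For a fixed $U$-statistic, $L$ is of order $1/n$. Ranks $1,2,3$ therefore give the rates $n^{-1/4}$, $n^{-1/2}$, $n^{-3/4}$, and we show that these are exact unless the diagonal of the kernel is an affine function of the eigenfunctions (Theorem \ref{lower} and Corollary \ref{ustat}). In rank four, the worst-case order lies between $n^{-1}\log n$ and $n^{-1}\log^2n$. We have not closed this last gap.

The main contribution concerns $d=2,3,4$. These ranks include the normal product and Laplace distributions. We make no claim of novelty for the exponent in rank one. For $d\geq5$, the theorem extends the rate of \cite{gz} to non-identically distributed summands and to $H\neq0$.

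We use characteristic functions rather than Stein's method. As in \cite{gotze79,gotze04,gz}, symmetrisation leads to a theta series, and hence to the average of a height function $\alpha$ over a circle in the space of lattices. The moment bound of Buterus, G\"otze, Hille and Margulis \cite{bghm} for such averages holds above a critical exponent, which forces $d\geq5$. We prove a bound at and below that exponent (Proposition \ref{height}). Its proof combines the system of inequalities of Eskin, Margulis and Mozes \cite{emm}, the spherical functions used in \cite{bghm}, and a version of the height function of Benoist and Quint \cite{bq}. In rank three, a bound on the modulus of the characteristic function loses a logarithm. We avoid this loss by stationary phase, in the spirit of \cite{esseen}, together with a count of lattice points near a cone. In rank two, the unbounded limiting density is handled by letting the amount of smoothing depend on $|S|$.

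Section \ref{sec2} introduces the limit laws and a smoothing lemma. Section \ref{sec3} contains the estimates for characteristic functions, and Section \ref{sec4} the general upper and lower bounds. Section \ref{sec5} treats $U$-statistics, VG approximation of bilinear forms, and sequence comparison. The more technical proofs are given in Section \ref{sec6}, and the standard facts that we use are listed in Appendix \ref{app}.

\section{The class of limit distributions}\label{sec2}

We identify $Q$ with an invertible symmetric matrix with eigenvalues $\lambda_1,\ldots,\lambda_d$, and write
\[
Q(s)=\ip{s}{Qs},\qquad Q^*(u)=\tfrac14\ip{u}{Q^{-1}u}.
\]
The bracket is extended bilinearly to $\mathbb{C}^d$. Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $Q$ and may change from line to line. The characteristic function of $Q(Z)$ satisfies
\begin{equation}\label{phi0}
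\phi_0(t)=\prod_{l=1}^d(1-2\ii\lambda_lt)^{-1/2},\qquad|\phi_0(t)|\leq C(1+|t|)^{-d/2}.
\end{equation}

In the parametrisation of \cite{g20}, the $\mathrm{VG}(r,\theta,\sigma,0)$ distribution has characteristic function $(1-2\ii\theta t+\sigma^2t^2)^{-r/2}$. For integer $r$, it is thus the law of $Q(Z)$ when $d=2r$ and $Q$ has the two eigenvalues $(\theta\pm\sqrt{\theta^2+\sigma^2})/2$, each with multiplicity $r$. We write $\mathrm{SVG}(r,\sigma,0)$ when $\theta=0$. In particular, $\mathrm{SVG}(r,1,0)$ is the law of the inner product of two independent standard normal vectors in $\R^r$.

The density of $Q(Z)$ is bounded for $d\geq3$, but may be unbounded for $d\leq2$. We therefore use the classical smoothing inequality in the following form.

\begin{lemma}\label{smooth}
There are functions $f^\pm$, with Fourier transforms supported in $[-1,1]$, such that
\begin{equation}\label{major}
0\leq\pm\big(f^\pm(y)-\mathbf{1}(y\leq0)\big)\leq C(1+y^2)^{-1}.
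\end{equation}
If $T>0$ and $X,Y$ are integrable with characteristic functions $\phi_X,\phi_Y$, then
\[
\E f^\pm(T(X-x))-\E f^\pm(T(Y-x))=\int m_T^\pm(t)\e^{-\ii tx}\big(\phi_X(t)-\phi_Y(t)\big)\dd t.
\]
Here $m_T^\pm$ vanishes outside $[-T,T]$, and $|m_T^\pm(t)|+|t\,(m_T^\pm)'(t)|\leq C/|t|$.
\end{lemma}

\begin{proof}
Let $\chi$ be a Schwartz probability density such that $\chi_1(t)=\int\chi(y)\e^{-\ii ty}\dd y$ vanishes outside $[-1,1]$. Let $f^\pm$ be the convolution of $\chi$ with $\mathbf{1}(y\leq0)\pm C_0(1+y^2)^{-1}$. Convolution with $\chi$ changes the indicator by $O((1+y^2)^{-1})$, and it changes $(1+y^2)^{-1}$ by a factor that is bounded above and below. Hence (\ref{major}) holds for large $C_0$. Fourier inversion gives the identity, with $m_T^\pm(t)=\chi_1(t/T)\big(\frac{\ii}{2\pi t}\pm\frac{C_0}{2T}\e^{-|t|/T}\big)$.
\end{proof}

\section{Bounds for the characteristic function}\label{sec3}

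In this section $W$ is given by (\ref{W}), $L$ is smaller than a suitable constant, and $R=L^{-1/2}$. We use two sets of conditions, both of which will be arranged by truncation:
\begin{itemize}
\item[(A)] $|\xi_j|\leq1$, \ $\frac12I\leq\sum_j\mathrm{Cov}(\xi_j)\leq2I$, \ $\sum_j(\E|\xi_j|^4+\mathrm{Var}\,\eta_j)\leq L$;
\item[(B)] $\E\eta_j=0$, \ $\sum_j|\E\xi_j|\leq L$, \ $\|\sum_j\E\xi_j\xi_j^{\mathsf T}-I\|\leq L$.
\end{itemize}
Put
\[
\phi(t)=\E\e^{\ii tW},\qquad\psi(z,t)=\E\e^{\ip{z}{S}+\ii tH}.
\]
Throughout, $z=v+\ii u$ with $u,v\in\R^d$ and $|v|\leq\sqrt d$.

The first lemma shows that, for the purpose of upper bounds, a general sum can be replaced by lattice sums. It refines the discretisation used in \cite{bg97,gz}. This lemma and the next are proved in Section \ref{sec6}.

\begin{lemma}\label{frames}
Assume (A), and let $\Theta(x)=\sum_{y\in\Z^d}\exp(-c_1R^2|x-2\pi y|^2)$ for a suitable constant $c_1>0$. The summands can be divided into two groups, with sums $(S_b,H_b)$ and transforms $\psi_b$, $b=1,2$, such that for all $z$ and $t$,
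\begin{equation}\label{geom}
|\psi_b(z,t)|\leq\E\e^{\ip{v}{S_b}}\,\exp\int\log\Theta\Big(\frac{B^{\mathsf T}u}{R}+\frac{t\vartheta}{R^2}\Big)\,\Pi_b(\mathrm{d}B,\mathrm{d}\vartheta).
\end{equation}
Here $\Pi_b$ is a probability measure, not depending on $z$ or $t$, on pairs consisting of a $d\times d$ matrix and a vector with $\|B\|+\|B^{-1}\|+|\vartheta|\leq C$.
\end{lemma}

Put $\Lambda_B=2\pi(B^{\mathsf T})^{-1}\Z^d$ and $\beta=-(B^{\mathsf T})^{-1}\vartheta/R$, so that $|\beta|\leq C/R$. By Jensen's inequality,
\begin{equation}\label{peaks}
|\psi_b(z,t)|\leq\E\e^{\ip{v}{S_b}}\int\sum_{k\in\Lambda_B}\e^{-c|u-Rk-t\beta|^2}\dd\Pi_b.
\end{equation}
Since $\psi=\psi_1\psi_2$, it follows that for every $t$ and every cube $\mathcal C$ of side $R$,
\begin{equation}\label{cube}
\int_{\mathcal C}|\psi(v+\ii u,t)|\dd u\leq C\,\E\e^{\ip{v}{S}}.
\end{equation}

\begin{lemma}\label{local}
Assume (A) and (B). Then $\E\e^{2\ip{v}{S_b}}\leq C$ for $b=1,2$. Moreover, there is $c_0>0$ such that for $|u|\leq c_0R$ and $|t|\leq R$,
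\begin{equation}\label{expand}
\big|\psi(z,t)-\e^{\ip{z}{z}/2}(1+P_t(z))\big|\leq CL(1+t^2)\e^{-c|u|^2},
\end{equation}
where $P_t$ is an odd polynomial of degree at most three with coefficients bounded by $C$.
\end{lemma}

Let $p_t$ be the odd polynomial defined by $\E[\e^{\ip{z}{Z}}p_t(Z)]=\e^{\ip{z}{z}/2}P_t(z)$. We normalise Fourier transforms on $\R^d$ by $G(s)=\int\widehat G(u)\e^{\ii\ip{u}{s}}\dd u$.

\begin{lemma}\label{fourier}
Assume (A) and (B). Let $G$ be a Schwartz function with $|\widehat G(u)|\leq a(1+|u|/D)^{-d-2}$, where $0<D\leq2R$. Then $|\E[G(S)\e^{\ip{v}{S}+\ii tH}]|\leq Ca$ for all $t$. If $|t|\leq R$, then
\[
\big|\E[G(S)\e^{\ip{v}{S}+\ii tH}]-\E[G(Z)\e^{\ip{v}{Z}}(1+p_t(Z))]\big|\leq CaL(1+t^2+D^2).
\]
\end{lemma}

\begin{proof}
The first expectation equals $\int\widehat G(u)\psi(v+\ii u,t)\dd u$. Dividing $\R^d$ into cubes of side $R$ and using (\ref{cube}) gives the first claim. It also gives
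\begin{equation}\label{outer}
\int_{|u|>c_0R}|\widehat G(u)\psi(v+\ii u,t)|\dd u\leq Ca(D/R)^{d+2}\leq CaLD^2.
\end{equation}
The corresponding Gaussian integral over $|u|>c_0R$ is $O(aL)$. On $|u|\leq c_0R$ we use (\ref{expand}).
\end{proof}

To apply this lemma to $\phi$, let $w(s)=\prod_l(2\cosh s_l)^{-1}$ and $G_t=w\e^{\ii tQ}$. The functions $w(s)\e^{\ip{v}{s}}$, $v\in\{\pm1\}^d$, sum to one, and so
\begin{equation}\label{rep}
\phi(t)=\sum_{v\in\{\pm1\}^d}\int\widehat G_t(u)\psi(v+\ii u,t)\dd u.
\end{equation}
For $t>0$, the Fourier transform of $\e^{\ii tQ}$ is $c_Qt^{-d/2}\e^{-\ii Q^*(u)/t}$, where $c_Q=\prod_l(-4\pi\ii\lambda_l)^{-1/2}$. Convolving with $\widehat w$ gives
\begin{equation}\label{fresnel}
\widehat G_t(u)=c_Qt^{-d/2}\e^{-\ii Q^*(u)/t}\,\Psi(1/t,u/t),
\end{equation}
where $\Psi(\epsilon,x)=\int\widehat w(y)\exp\big(-\ii\epsilon Q^*(y)+\tfrac{\ii}{2}\ip{y}{Q^{-1}x}\big)\dd y$. For $0\leq\epsilon\leq1$, the functions $\Psi(\epsilon,\cdot)$ and $\partial_\epsilon\Psi(\epsilon,\cdot)$ form a bounded set in the Schwartz space. Also, $\Psi(0,0)=2^{-d}$.

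\begin{proposition}\label{low}
Assume (A) and (B). For $|t|\leq R$,
\[
|\phi(t)-\phi_0(t)|\leq CL|t|(1+|t|)^{1-d/2}.
\]
\end{proposition}

\begin{proof}
We may take $t>0$. For $t\geq1$, apply Lemma \ref{fourier} to $G_t$ with $a=Ct^{-d/2}$ and $D=t$, and sum over $v$. The term containing $p_t$ vanishes, because $Q$ is even and $p_t$ is odd. For $t<1$, apply the lemma to $G_t-w$ with $a=Ct$ and $D=1$. This bounds $(\phi(t)-\E\e^{\ii tH})-(\phi_0(t)-1)$ by $CLt$. Finally, $|\E\e^{\ii tH}-1|\leq Lt^2$.
\end{proof}

For $|t|>R$ we need an estimate on the space of lattices. For a lattice $\Lambda\subset\R^N$, let $\alpha_j(\Lambda)$ be the reciprocal of the smallest covolume of a sublattice of rank $j$. Put $\alpha_0=1$ and $\alpha=\max_j\alpha_j$. Let $\mathrm{d}\kappa$ be the uniform probability measure on $K=\mathrm{SO}(2)$, and write
\[
\sa_s=\begin{pmatrix}s&0\\0&1/s\end{pmatrix},\qquad\su_\tau=\begin{pmatrix}1&\tau\\0&1\end{pmatrix}.
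\]
A finite-dimensional representation of $\mathrm{SL}_2(\R)$ is a direct sum of symmetric powers $\mathrm{Sym}^\nu\R^2$. We call $\nu$ the \emph{degree} of the component.

\begin{proposition}\label{height}
Let $\mathrm{SL}_2(\R)$ act linearly on $\R^N$, $N\geq2$. Let $\omega_0,\ldots,\omega_N$ be a strictly concave sequence with $\omega_0=\omega_N=0$ and maximum $\omega$, such that every component of $\bigwedge^j\R^N$ has degree at most $\omega_j$. Suppose that the covolume of $\Lambda$ and $\alpha(\Lambda)$ are at most $A_0$. Then, for $s\geq1$,
\[
\int_K\alpha(\sa_s\kappa\Lambda)^{2p/\omega}\dd\kappa\leq CE_p(s),\qquad E_p(s)=\begin{cases}1,&0<p<1,\\ \log2s,&p=1,\\ s^{2p-2},&p>1.\end{cases}
\]
The constant depends only on the action, the $\omega_j$, $A_0$ and $p$.
\end{proposition}

We use the proposition for two actions. The first is on $\R^2\otimes\R^d=\R^d\times\R^d$. The largest eigenvalue of $\sa_s$ on $\bigwedge^j$ is then $s^{\min(j,2d-j)}$, so we may take $\omega_j=j(2d-j)/d$ and $\omega=d$. For this action, the case $p>1$ is due to \cite{bghm}. The second is on $\mathrm{Sym}^2\R^2$, with $(\omega_j)=(0,2,2,0)$. For this action, the case $p=1$ is due to \cite{emm}, and it gives the following count. Both the proposition and the corollary are proved in Section \ref{sec6}.

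\begin{corollary}\label{cone}
Let $d=3$ and $\|B\|+\|B^{-1}\|\leq C$. For $X\geq1$ and $\Delta\geq0$,
\[
\#\{k\in\Lambda_B:|k|\leq X,\ |Q^*(k)|\leq\Delta\}\leq CX(\Delta+\log^22X).
\]
\end{corollary}

\begin{proposition}\label{high}
Assume (A) and let $d\geq4$. Then
\begin{equation}\label{highint}
\int_R^{R^2}|\phi(t)|\frac{\mathrm{d}t}{t}\leq C\rho_d(L).
\end{equation}
\end{proposition}

\begin{proof}
Let $\widetilde S_2$ be the difference of two independent copies of $S_2$. The only term of $W$ that involves both groups of summands is $2\ip{S_1}{QS_2}$. The Cauchy--Schwarz inequality with respect to the first group therefore gives
\[
|\phi(t)|^2\leq\E|\psi_1(2\ii tQ\widetilde S_2,0)|.
\]
By (\ref{geom}) and (\ref{holder}),
\[
|\phi(t)|^2\leq\exp\int\log\E\,\Theta(2tB^{\mathsf T}Q\widetilde S_2/R)\dd\Pi_1.
\]
Poisson summation gives $\Theta(\cdot)=CR^{-d}\sum_{x\in\Z^d}\e^{-c|x|^2/R^2}\e^{\ii\ip{x}{\cdot}}$. Hence the last expectation equals
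\[
CR^{-d}\sum_{x\in\Z^d}\e^{-c|x|^2/R^2}|\psi_2(2\ii tQBx/R,0)|^2.
\]
Now use $|\psi_2|^2\leq|\psi_2|$, and apply (\ref{geom}) and (\ref{holder}) again, with $B'$ distributed according to $\Pi_2$. Put $\tau=t/R^2$ and $A=B'^{\mathsf T}QB/\pi$, so that $\|A\|+\|A^{-1}\|\leq C$. We find that $|\phi(t)|^2$ is at most $CR^{-d}$ times the geometric mean, under $\Pi_1\otimes\Pi_2$, of
\[
\sum_{x,y\in\Z^d}\exp\big(-cR^2|y+\tau Ax|^2-c|Ax|^2/R^2\big).
\]
By (\ref{count}), this sum is at most $C\alpha(\sa_R\su_\tau\Lambda)$, where $\Lambda=\Z^d\times A\Z^d$. Taking square roots and then using Jensen's inequality,
\begin{equation}\label{weyl}
|\phi(t)|\leq CR^{-d/2}\iint\alpha(\sa_R\su_\tau\Lambda)^{1/2}\dd\Pi_1\dd\Pi_2.
\end{equation}

Fix $A$ and $\tau\in[1/R,1]$. The lattice $\Lambda'=\sa_{1/\tau}\su_\tau\Lambda$ consists of the vectors $(y/\tau+Ax,\tau Ax)$. If such a vector has norm below a small constant, then $|y|<1$. This forces $y=0$, and then $x=0$. Hence $\alpha(\Lambda')\leq C$.

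For $0\leq h\leq1$ we have $\sa_R\su_{\tau+h\tau^2}\Lambda=\sa_{R\tau}\su_h\Lambda'$. The matrix $\su_h$ is the product $\mathsf l\kappa$ of a bounded lower triangular matrix and a rotation through the angle $\arctan h$. The conjugate $\sa_s\mathsf l\sa_s^{-1}$ is bounded for $s\geq1$. Proposition \ref{height} with $p=d/4$ therefore gives
\[
\int_0^1\alpha(\sa_R\su_{\tau+h\tau^2}\Lambda)^{1/2}\dd h\leq CE_{d/4}(R\tau).
\]
Cover $[1/R,1]$ by consecutive intervals of the form $[\tau,\tau+\tau^2]$. By (\ref{weyl}), the integral in (\ref{highint}) is at most
\[
CR^{-d/2}\int_{1/R}^2E_{d/4}(R\tau)\frac{\mathrm{d}\tau}{\tau}.
\]
This is $O(R^{-2}\log^2R)$ for $d=4$, and $O(R^{-2})$ for $d\geq5$.
\end{proof}

For $d=3$, the same argument only gives $L^{3/4}\log(1/L)$. The next proposition removes the logarithm by exploiting the oscillation in $t$.

\begin{proposition}\label{three}
Assume (A) and (B) and let $d=3$. Suppose that $m\in C^1[R,\infty)$ vanishes for $t\geq R^{3/2}$ and satisfies $|m(t)|+t|m'(t)|\leq1/t$. Then, for all $x\in\R$,
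\[
\bigg|\int_R^\infty m(t)\e^{-\ii tx}\phi(t)\dd t\bigg|\leq CL^{3/4}.
\]
\end{proposition}

\begin{proof}
Let $M\leq R^{1/2}$ be a power of two, let $T=MR$, and let $\mathcal I_M$ be the part of the integral over $[T,2T]$. By (\ref{rep}) and (\ref{fresnel}), $\mathcal I_M$ is the sum over $v$ of $c_Q\iint\e^{\ii\Phi}A\dd t\dd u$, where
\[
\Phi=-\frac{Q^*(u)}{t}-tx,\qquad A=m(t)t^{-3/2}\Psi(1/t,u/t)\psi(v+\ii u,t).
\]
The Cauchy--Schwarz inequality and Lemma \ref{local} give $|\partial_t\psi_b|\leq C/R$. Since $\psi=\psi_1\psi_2$,
\[
|A|+R|\partial_tA|\leq CT^{-5/2}(1+|u|/T)^{-10}(|\psi_1|+|\psi_2|).
\]

Cut $[T,2T]$ into $M$ intervals $I$ of length $R$. For $t\in I$, let $J(u,t)$ be the supremum of $|\int_{I'}\e^{\ii\Phi}|$ over subintervals $I'\subset I$. Integration by parts gives
\[
\bigg|\int_I\e^{\ii\Phi}A\dd t\bigg|\leq\frac CR\int_IJ(u,t)\big(|A|+R|\partial_tA|\big)\dd t.
\]
We now insert (\ref{peaks}). It follows that $|\mathcal I_M|$ is bounded by the supremum, over $B$ and $|\beta|\leq C/R$, of
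\begin{equation}\label{IM}
CT^{-5/2}\sum_{k\in\Lambda_B}\int_{\R^3}\e^{-c|u'|^2}\int_T^{2T}(1+|u|/T)^{-10}\frac{J(u,t)}{R}\dd t\dd u',
\end{equation}
in which $u=Rk+t\beta+u'$.

Fix $k$ and $u'$. Put $\varrho_k=1+|k|/M$, $y_k=Q^*(k)/M^2$ and $\ell=\log2M$. Since $|u-Rk|\leq CM+|u'|$,
\[
|Q^*(u)/T^2-y_k|\leq\epsilon:=C\varrho_k(1+|u'|)^2/R,\qquad\varrho_k\leq C(1+|u|/T)(1+|u'|).
\]
We claim that, with $\bar y_k=|y_k|+1/R$,
\begin{equation}\label{Jint}
\frac1R\int_T^{2T}J(u,t)\dd t\leq C\varrho_k(1+|u'|)^2\bigg(\sqrt{\frac{T}{\bar y_k}}+\frac{M\ell}{\bar y_k}\bigg).
\end{equation}
If $|y_k|\leq2\epsilon$, this follows from $J\leq R$. Suppose that $|y_k|>2\epsilon$. Then $|\Phi''|\geq c|y_k|/T$, so (\ref{vdc}) gives $J\leq C\sqrt{T/|y_k|}$. Let $h(t)=y_kT^2/t^2-x$. On the interval $I$ containing $t$, the derivative $\Phi'$ differs from $h(t)$ by at most $\epsilon'=\epsilon+C|y_k|/M$. Thus (\ref{vdc}) also gives $J\leq C/|h(t)|$ whenever $|h(t)|\geq2\epsilon'$. The function $h$ is monotone, $|h'|$ is comparable to $|y_k|/T$, and the range of $h$ has length at most $|y_k|$. The left-hand side of (\ref{Jint}) is therefore at most
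\[
\frac{CM}{|y_k|}\Big(\epsilon'\min\big(R,\sqrt{T/|y_k|}\big)+\ell\Big)\leq C\bigg(\frac{T\epsilon}{|y_k|}+\sqrt{\frac{T}{|y_k|}}+\frac{M\ell}{|y_k|}\bigg),
\]
which proves the claim.

Substituting (\ref{Jint}) into (\ref{IM}) and integrating over $u'$, we are left with
\[
CT^{-5/2}\sum_{k\in\Lambda_B}\varrho_k^{-9}\bigg(\sqrt{\frac{T}{\bar y_k}}+\frac{M\ell}{\bar y_k}\bigg).
\]
We have $\sum_k\varrho_k^{-9}\leq CM^3$. Corollary \ref{cone}, applied with $X=2^iM$ for $i\geq0$, gives
\[
\sum_{k:\,|y_k|\leq y}\varrho_k^{-9}\leq C(yM^3+M\ell^2).
\]
Use the first bound for the terms with $|y_k|>1$, and the second for dyadic $y\in[1/R,1]$. As $M\leq R^{1/2}$, we obtain
\begin{align*}
|\mathcal I_M|&\leq CT^{-5/2}\big(M^3T^{1/2}+M^4\log^2R+M^2R\ell^3\big)\\
&\leq C\big(MR^{-2}+M^{-1/2}R^{-3/2}\log^32M\big).
\end{align*}
The sum over $M$ is $O(R^{-3/2})=O(L^{3/4})$.
\end{proof}

\section{General Kolmogorov error bounds}\label{sec4}

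\begin{theorem}\label{main}
Let $Q$ be a non-degenerate quadratic form on $\R^d$, $d\geq1$. Let $(\xi_j,\eta_j)\in\R^d\times\R$ be finitely many independent centred random vectors with $\sum_j\mathrm{Cov}(\xi_j)=I$, and suppose that $L=\sum_j(\E|\xi_j|^4+\E\eta_j^2)<\infty$. Then $W=Q(\sum_j\xi_j)+\sum_j\eta_j$ satisfies
\[
\dK(W,Q(Z))\leq C\rho_d(L),
\]
where $\rho_d$ is given by (\ref{rate}) and $C$ depends only on $Q$.
\end{theorem}

\begin{proof}
We may suppose that $L$ is small. Replace $\xi_j$ by $\xi_j\mathbf{1}(|\xi_j|\leq1)$. This changes $W$ with probability at most $L$, and the new summands satisfy (A) and (B). Proposition \ref{low} and (\ref{phi0}) give
\begin{equation}\label{lowint}
\int_0^R|\phi(t)-\phi_0(t)|\frac{\mathrm{d}t}{t}+\int_R^\infty|\phi_0(t)|\frac{\mathrm{d}t}{t}\leq C\rho_d(L).
\end{equation}

Suppose first that $d\neq2$. By Lemma \ref{smooth} and the identity $(1+T^2y^2)^{-1}=\frac{1}{2T}\int\e^{-|t|/T+\ii ty}\dd t$,
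\[
\dK(W,Q(Z))\leq\sup_{x,\pm}\bigg|\int m_T^\pm(t)\e^{-\ii tx}(\phi-\phi_0)(t)\dd t\bigg|+\frac CT\int\e^{-|t|/T}|\phi_0(t)|\dd t.
\]
The last term is $O(T^{-1/2})$ if $d=1$, and $O(T^{-1})$ if $d\geq3$. Negative $t$ are handled by complex conjugation. For $d=1$, take $T=R$ and use (\ref{lowint}). For $d=3$, take $T=R^{3/2}$ and use (\ref{lowint}) with Proposition \ref{three}. For $d\geq4$, take $T=R^2$ and use (\ref{lowint}) with Proposition \ref{high}.

Now let $d=2$, and let $j_0$ be the largest integer with $4^{j_0}\leq R$. Put $g_0=1$, $g_j(s)=\exp(-4^j|s|^2)$ for $1\leq j\leq j_0$, and $g_{j_0+1}=0$. Let $T_j=2^jR$ and $f_j(y)=f^+(T_j(y-x))$, and define
\begin{align*}
F(s,y)&=\sum_{j=0}^{j_0}(g_j-g_{j+1})(s)f_j(y)\\
&=f_0(y)+\sum_{j=1}^{j_0}g_j(s)(f_j-f_{j-1})(y).
\end{align*}
The weights $g_j-g_{j+1}$ are non-negative and sum to one, so $F(s,y)\geq\mathbf{1}(y\leq x)$.

We first bound the smoothing error under the Gaussian law. The function
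\[
\E\e^{-\gamma|Z|^2+\ii tQ(Z)}=\prod_{l=1}^2(1+2\gamma-2\ii\lambda_lt)^{-1/2}
\]
has $\gamma$-derivative $O((1+\gamma+|t|)^{-2})$. For $j<j_0$, the measure $\E[(g_j-g_{j+1})(Z);Q(Z)\in\cdot\,]$ thus has Fourier transform $O(4^j(4^j+|t|)^{-2})$, and hence has density at most $C$. Also, $\E g_{j_0}(Z)\leq C/R$. By (\ref{major}),
\[
\E F(Z,Q(Z))-\mathbb{P}(Q(Z)\leq x)\leq C\sum_jT_j^{-1}+C/R\leq C/R.
\]

Next we compare $\E F(S,W)$ with $\E F(Z,Q(Z))$. By (\ref{lowint}), the term $f_0$ contributes $O(1/R)$. The function $f_j-f_{j-1}$ has $L^1$ norm at most $C/T_j$, and its Fourier transform is supported in $[-T_j,T_j]$. The $j$th term therefore contributes at most
\begin{equation}\label{jterm}
\frac{C}{T_j}\int_{-T_j}^{T_j}\big|\E[g_j(S)\e^{\ii tW}]-\E[g_j(Z)\e^{\ii tQ(Z)}]\big|\dd t.
\end{equation}
The function $G=g_j\e^{\ii tQ}$ is an even complex Gaussian. For $|t|\leq T_j$, it satisfies the hypothesis of Lemma \ref{fourier} with
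\[
a=C(4^j+|t|)^{-1},\qquad D=2^{-j}(4^j+|t|)\leq2R.
\]
Taking $v=0$ in that lemma shows that the integrand in (\ref{jterm}) is at most $CL(4^j+|t|)\leq C/R$ for $|t|\leq R$, and at most $C/|t|$ for $R<|t|\leq T_j$. Hence (\ref{jterm}) is at most $Cj2^{-j}/R$. Summing over $j$ gives
\[
\mathbb{P}(W\leq x)\leq\mathbb{P}(Q(Z)\leq x)+CL^{1/2}.
\]
The same argument with $f^-$ gives the reverse inequality.
\end{proof}

For $d\leq3$, the order in Theorem \ref{main} is attained as soon as $H$ has a component that is uncorrelated with $S$. No lattice structure is needed for this.

\begin{theorem}\label{lower}
Let $d\leq3$. Let $(X_j,Y_j)$ be i.i.d.\ copies of a centred vector $(X,Y)\in\R^d\times\R$ with $\mathrm{Cov}(X)=I$ and $\E|X|^4+\E Y^2<\infty$. Suppose that $Y$ is not almost surely a linear function of $X$. Then $W_n=Q(n^{-1/2}\sum_{j\leq n}X_j)+n^{-1}\sum_{j\leq n}Y_j$ satisfies
\[
\liminf_{n\to\infty}n^{d/4}\dK(W_n,Q(Z))>0.
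\]
\end{theorem}

\begin{proof}
Constants may now depend on the law of $(X,Y)$. Truncate as in the previous proof, at a cost of $O(1/n)=o(n^{-d/4})$. Put $b=\E XY$ and $\varsigma^2=\E Y^2-|b|^2$, which is positive by assumption. Let $t=s\sqrt n$ with $s\in[s_1,2s_1]$, where $s_1>0$ is small enough that $t\leq R$.

The central limit theorem and the exponential moment bound in Lemma \ref{local} give
\[
\psi(z,t)\to\exp\big(\tfrac12\ip{z+\ii sb}{z+\ii sb}-\tfrac12s^2\varsigma^2\big).
\]
The integral of this limit over $u$ is $(2\pi)^{d/2}\e^{-s^2\varsigma^2/2}$. Consider $t^{d/2}\phi(t)$, as given by (\ref{rep}) and (\ref{fresnel}). By (\ref{outer}), the region $|u|>c_0R$ contributes $O(s^3)$. On the remaining region, (\ref{expand}) allows us to use dominated convergence, and the contribution tends to $\gamma\e^{-s^2\varsigma^2/2}$, where $\gamma=(2\pi)^{d/2}c_Q$. Also, $t^{d/2}\phi_0(t)\to\gamma$. If $s_1$ is small enough, it follows that
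\[
\limsup_{n\to\infty}\,\mathrm{Re}\big[\gamma^{-1}t^{d/2}(\phi(t)-\phi_0(t))\big]\leq\e^{-s^2\varsigma^2/2}-1+Cs^3\leq-cs_1^2.
\]
The quantities in square brackets are uniformly bounded, by Proposition \ref{low}.

Let $\chi\geq0$ be a non-zero smooth function supported in $[s_1,2s_1]$, and put $f_n(y)=\int\chi(s)s^{d/2}\e^{\ii s\sqrt ny}\dd s$. Fatou's lemma gives $|\E f_n(W_n)-\E f_n(Q(Z))|\geq cn^{-d/4}$ for large $n$. The left-hand side is at most $\|f_n'\|_{L^1}\dK(W_n,Q(Z))$, and $\|f_n'\|_{L^1}$ does not depend on $n$.
\end{proof}

\begin{remark}
The hypothesis on $Y$ cannot simply be dropped. If $Y=0$, $d=2$ and $Q$ is positive definite, then Esseen's bound $O(n^{-2/3})$ applies, and finding the exact rate would solve the Gauss circle problem (see \cite{gz}). We do not address that problem. If $Y=0$ and $d=4$, Theorem \ref{main} improves Esseen's $O(n^{-4/5})$ to $O(n^{-1}\log^2n)$, for forms of every signature.
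\end{remark}

\section{Applications}\label{sec5}

\subsection{Degenerate $U$-statistics}

Let $X_1,X_2,\ldots$ be i.i.d.\ with values in a measurable space. Let $h$ be a symmetric kernel with $\E h(x,X_1)=0$ for almost all $x$, and with $\E h(X_1,X_2)^4<\infty$. Suppose that the associated integral operator has rank $d$, with non-zero eigenvalues $\lambda_l$ and orthonormal eigenfunctions $e_l$. Put
\[
U_n=\frac1n\sum_{1\leq i\neq j\leq n}h(X_i,X_j),\qquad U_\infty=\sum_{l=1}^d\lambda_l(Z_l^2-1).
\]
We call $\sum_l\lambda_le_l(x)^2$ the \emph{diagonal} of $h$.

\begin{corollary}\label{ustat}
For $1\leq d<\infty$, we have $\dK(U_n,U_\infty)=O(\rho_d(1/n))$. If $d\leq3$ and the diagonal of $h$ is not almost surely an affine function of $e_1,\ldots,e_d$, then $\dK(U_n,U_\infty)$ has exact order $n^{-d/4}$.
\end{corollary}

\begin{proof}
Let $e=(e_1,\ldots,e_d)$ and $Q=\mathrm{diag}(\lambda_l)$. The vector $e(X_1)$ is centred and has identity covariance. Its fourth moment is finite, since $\lambda_l^2e_l(x)^2\leq\E h(x,X_1)^2$. Now $U_n+\mathrm{tr}\,Q$ has the form (\ref{W}), with
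\[
\xi_j=n^{-1/2}e(X_j),\qquad\eta_j=n^{-1}\big(\mathrm{tr}\,Q-Q(e(X_j))\big).
\]
Apply Theorems \ref{main} and \ref{lower}.
\end{proof}

Kernels of infinite rank have the rate $O(n^{-1})$ by \cite{bg99}, so every rank is now covered.

\begin{remark}\label{atoms}
(i) Let $X_1$ be uniform on $[0,2\pi]$ and $h(x,y)=\sum_{l\leq d}\cos(lx)\cos(ly)$. The diagonal contains the term $\cos(2dx)$. For $d\leq3$ the rate is therefore exactly $n^{-d/4}$, although both the kernel and the data are smooth.

(ii) Let $X_1$ be uniform on $\{\pm1\}^d$ and $h(x,y)=\ip{x}{Qy}$. If $Q=I$, then $nU_n$ is integer valued with standard deviation $O(n)$. So $U_n$ has an atom of mass at least $c/n$, and the rate for $d\geq5$ is optimal.

(iii) In the same example, take $Q=\mathrm{diag}(1,1,-1,-1)$, for which $U_\infty$ has a Laplace distribution. Let $n$ be even. The sum $\sum_jX_j$ takes each value in $2\Z^4$ of norm at most $\sqrt n$ with probability at least $cn^{-2}$. For $a,b\in\Z^2$, the vector $2(a+b,a-b)$ is a zero of $Q$ whenever $\ip{a}{b}=0$. Take $a$ and $b$ to be multiples of a primitive vector $p\in\Z^2$ and of its rotation through a right angle. This gives at least $c\sum_{|p|\leq c\sqrt n}n/|p|^2\geq cn\log n$ zeros of norm at most $\sqrt n$. Hence $\mathbb{P}(U_n=0)\geq cn^{-1}\log n$, and at most one logarithm can be removed in rank four.
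\end{remark}

\subsection{Variance-gamma approximation of bilinear forms}

By Section \ref{sec2}, Theorem \ref{main} applies to every $\mathrm{VG}(r,\theta,\sigma,0)$ limit with integer $r$. It gives the orders $L^{1/2}$ for $r=1$, $L\log^2(1/L)$ for $r=2$, and $L$ for $r\geq3$. We record the two-sample case.

\begin{corollary}\label{bilinear}
Let $X_1,\ldots,X_m,Y_1,\ldots,Y_n$ be independent centred vectors in $\R^r$ with identity covariance. Let $V\sim\mathrm{SVG}(r,1,0)$ and $L=m^{-2}\sum_i\E|X_i|^4+n^{-2}\sum_j\E|Y_j|^4$. Then
\[
\dK\bigg(\frac{1}{\sqrt{mn}}\Big\langle\sum_iX_i,\sum_jY_j\Big\rangle,\,V\bigg)\leq C_r\,\rho_{2r}(L).
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the vectors $(X_i/\sqrt m,0)$ and $(0,Y_j/\sqrt n)$ in $\R^{2r}$, with $H=0$.
\end{proof}

For $r=1$ this is the order $m^{-1/2}+n^{-1/2}$ conjectured in \cite{g20}. That special case also follows from the Berry--Esseen theorem by conditioning on one factor at a time. Theorem \ref{main} gives the same order when the factors are dependent and a diagonal term is present.

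\subsection{Sequence comparison}

Consider two independent sequences, of lengths $m+k-1$ and $n+k-1$, of i.i.d.\ letters from an alphabet of size $q\geq2$. We assume that the two sequences have the same letter distribution and that every letter has positive probability. For a word $\mathbf w$ of length $k$, let $p_{\mathbf w}$ be its probability, and let $X_{\mathbf w}$ and $Y_{\mathbf w}$ be its counts in the two sequences. Following \cite{reinert}, put
\[
D_2^*=\sum_{\mathbf w}\frac{(X_{\mathbf w}-mp_{\mathbf w})(Y_{\mathbf w}-np_{\mathbf w})}{\sqrt{mn}\,p_{\mathbf w}}.
\]
For uniform letters, $D_2^*=(q^kD_2-mn)/\sqrt{mn}$, where $D_2=\sum_{\mathbf w}X_{\mathbf w}Y_{\mathbf w}$.

\begin{theorem}\label{d2}
Let $V=\sum_{l=1}^k(k-l+1)V_l$, where the $V_l\sim\mathrm{SVG}(r_l,1,0)$ are independent, $r_1=q-1$, and $r_l=(q-1)^2q^{l-2}$ for $l\geq2$. Put $r=\sum_lr_l=(q-1)q^{k-1}$. Then
\[
\dK(D_2^*,V)\leq C\rho_{2r}(m^{-1}+n^{-1}),
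\]
where $C$ depends only on $k$ and the letter distribution. In particular, the error is $O(m^{-1}+n^{-1})$ unless $(q,k)$ is $(2,1)$, $(2,2)$ or $(3,1)$.
\end{theorem}

\begin{proof}
Let $e_0=1,e_1,\ldots,e_{q-1}$ be an orthonormal basis for the letter distribution. For $\pi\in\{0,\ldots,q-1\}^k$ and a word $\mathbf w$, let $e_\pi(\mathbf w)$ be the product over $l$ of $e_{\pi_l}$ evaluated at the $l$th letter. Let $\mathbf w_1,\ldots,\mathbf w_m$ be the successive words of the first sequence, and put $N_\pi=\sum_ie_\pi(\mathbf w_i)$. Primes refer to the second sequence. Since $\mathbf{1}(\mathbf w=\mathbf w')/p_{\mathbf w}=\sum_\pi e_\pi(\mathbf w)e_\pi(\mathbf w')$,
\[
D_2^*=(mn)^{-1/2}\sum_{\pi\neq0}N_\pi N'_\pi.
\]
For $k=1$ the result is now Corollary \ref{bilinear}. Suppose that $k\geq2$, so that $d=2r\geq4$, and that $m$ and $n$ are large.

Group the patterns $\pi\neq0$ into classes $\mathfrak c$ of translates. There are $r_l$ classes whose non-zero entries span $l$ positions, and each of these has $k-l+1$ members. Within a class, the $N_\pi$ differ by $O(1)$. Let $g_{\mathfrak c}$ be the average of the $e_\pi$ over $\mathfrak c$, and let $g=(g_{\mathfrak c})$, which takes values in $\R^r$. Then
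\[
D_2^*=Q(S)+O((mn)^{-1/2}),\qquad S=\Big(m^{-1/2}\sum_ig(\mathbf w_i),\ n^{-1/2}\sum_jg(\mathbf w_j')\Big),
\]
where $Q(s,s')=\sum_{\mathfrak c}|\mathfrak c|s_{\mathfrak c}s'_{\mathfrak c}$. The variable $Q(Z)$ has the law of $V$ and has a bounded density, so the remainder may be ignored.

For $d\geq4$ and $H=0$, the proof of Theorem \ref{main} used only (\ref{cube}) with a bounded right-hand side, (\ref{expand}) and (\ref{highint}). We verify these with $L=C(m^{-1}+n^{-1})$.

Choose one pattern $\pi$ from each class, namely the one with $\pi_1\neq0$. The resulting variables $e_\pi(\mathbf w_i)$ are orthonormal as $\pi$ and $i$ vary. It follows that the sum of $g(\mathbf w_i)$ over a block of $b$ consecutive indices has covariance $bI+O(\sqrt b)$. This remains true conditionally on the first $k-1$ and last $k-1$ letters involved in the block, since those letters affect only $O(1)$ terms. Divide both index ranges into blocks with lengths between $b$ and $2b$, for a large constant $b$, and condition on these end letters for every block. The normalised block sums are then independent and satisfy (A). Thus (\ref{cube}) and (\ref{highint}) hold conditionally, and hence unconditionally.

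The words form a stationary Markov chain, and the $k$th power of its transition matrix has rank one. By analytic perturbation of a simple eigenvalue, for small $\zeta\in\mathbb{C}^r$,
\[
\E\exp\Big\langle\zeta,\sum_{i\leq m}g(\mathbf w_i)\Big\rangle=\mu(\zeta)^m\mu_1(\zeta)+O(2^{-m}),
\]
where $\mu$ and $\mu_1$ are analytic and equal to one at the origin. The sum is centred for every $m$, so both functions have zero gradient there. The covariance formula then gives $\log\mu(\zeta)=\frac12\ip{\zeta}{\zeta}+P(\zeta)+O(|\zeta|^4)$, for a cubic form $P$. Taking $\zeta=z/\sqrt m$ with $|u|\leq c\sqrt m$, the expectation equals
\[
\e^{\ip{z}{z}/2}\big(1+m^{-1/2}P(z)\big)+O(m^{-1}\e^{-c|u|^2}).
\]
Multiplying the expansions for the two sequences gives (\ref{expand}), and also shows that $\E\e^{\ip{v}{S}}\leq C$.
\end{proof}

\begin{remark}
For uniform letters and $m=n$, the variable $nD_2^*$ is integer valued. As in Remark \ref{atoms}, the order $n^{-1}$ is therefore optimal. If also $(q,k)=(2,1)$ and $n$ is even, then $\mathbb{P}(D_2^*=0)\geq cn^{-1/2}$, so the bound is optimal in that case too.
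\end{remark}

\section{Further proofs}\label{sec6}

\noindent\emph{Proof of Lemma \ref{frames}.}
Let $(\tilde\xi_j,\tilde\eta_j)$ be the difference of two independent copies of $(\xi_j,\eta_j)$. Since $|\ip{v}{\xi_j}|\leq\sqrt d$,
\begin{equation}\label{sym}
\big|\E\e^{\ip{z}{\xi_j}+\ii t\eta_j}\big|^2\leq\big(\E\e^{\ip{v}{\xi_j}}\big)^2\Big(1-\e^{-4\sqrt d}\,\E\big[1-\cos(\ip{u}{\tilde\xi_j}+t\tilde\eta_j)\big]\Big).
\end{equation}

Let $\Omega_j=\{0<|\tilde\xi_j|\leq8/R\}$ and $\Sigma_j=\E[\tilde\xi_j\tilde\xi_j^{\mathsf T};\Omega_j]$. As $\sum_j\E|\tilde\xi_j|^4\leq16L$, we have $\sum_j\Sigma_j\geq\frac34I$. Also, $\mathrm{tr}\,\Sigma_j\leq64L$ and $\sum_j\mathrm{tr}\,\Sigma_j\leq4d$. With independent random signs, the expected squared Hilbert--Schmidt norm of $\sum_j\pm\Sigma_j$ is at most $256dL\leq\frac1{16}$. Hence there is a partition $\mathcal J_1\cup\mathcal J_2$ of the indices with $\sum_{j\in\mathcal J_b}\Sigma_j\geq\frac14I$ for $b=1,2$.

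On $\Omega_j$ put $n_j=\lfloor8/(R|\tilde\xi_j|)\rfloor$. Define a measure $\mu_b$ on pairs $(x,y)\in\R^d\times\R$ by
\[
\int f\dd\mu_b=\sum_{j\in\mathcal J_b}\E\big[(Rn_j)^{-2}f(Rn_j\tilde\xi_j,R^2n_j\tilde\eta_j);\Omega_j\big].
\]
It is carried by $4\leq|x|\leq8$, and it satisfies
\[
\int xx^{\mathsf T}\dd\mu_b=\sum_{j\in\mathcal J_b}\Sigma_j,\qquad\int y^2\dd\mu_b\leq2.
\]
Its total mass thus lies between $c$ and $C$. The inequality $1-\cos n\theta\leq n^2(1-\cos\theta)$ and (\ref{sym}) give
\begin{equation}\label{levy}
|\psi_b(z,t)|\leq\E\e^{\ip{v}{S_b}}\exp\bigg(-cR^2\int\Big[1-\cos\Big(\frac{\ip{u}{x}}{R}+\frac{ty}{R^2}\Big)\Big]\dd\mu_b\bigg).
\end{equation}

Draw $d$ independent points $(x_l,y_l)$ from the normalisation of $\mu_b$. Let $B$ have columns $x_l$, and let $\vartheta=(y_l)$. Then $B$ is bounded, $\E(\det B)^2=d!\det\E x_1x_1^{\mathsf T}\geq c$, and $\E|\vartheta|^2\leq C$. For suitable constants, the event $\{|\det B|\geq c,\ |\vartheta|\leq C\}$ therefore has probability at least $c$. Let $\Pi_b$ be the law of $(B,\vartheta)$ given this event. The integral in (\ref{levy}) is at least
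\[
c\int\mathrm{dist}\big(B^{\mathsf T}u/R+t\vartheta/R^2,\,2\pi\Z^d\big)^2\dd\Pi_b,
\]
and (\ref{geom}) follows. \hfill$\Box$

\vspace{3mm}

\noindent\emph{Proof of Lemma \ref{local}.}
The first claim follows from $\E\e^{2\ip{v}{\xi_j}}\leq\exp(C|\E\xi_j|+C\E|\xi_j|^2)$. Put
\[
P_t(z)=\sum_j\E\big[\tfrac16\ip{z}{\xi_j}^3+\ii t\eta_j\ip{z}{\xi_j}\big].
\]
By the Cauchy--Schwarz inequality, $|P_t(z)|\leq CR^{-1}(|z|^3+|t||z|)$.

Let $|u|\leq c_0R$ and $|t|\leq R$. Then $|t\beta|\leq C$, so for small $c_0$, (\ref{peaks}) gives $|\psi(z,t)|\leq C\e^{-c|u|^2}$. The other term in (\ref{expand}) satisfies the same bound. This proves (\ref{expand}) when $|u|>R^{1/4}$ or $|t|>c_2R$, for any fixed $c_2>0$.

In the remaining range, let $\varphi_j=\E\e^{\ip{z}{\xi_j}+\ii t\eta_j}$. Since $\E|\xi_j|^2\leq1/R$, for small $c_2$ we have
\[
|\varphi_j-1|\leq C\big(|z||\E\xi_j|+|z|^2\E|\xi_j|^2+t^2\E\eta_j^2\big)\leq\tfrac12.
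\]
The same estimate gives $\sum_j|\varphi_j-1|^2\leq CL(1+|u|^4+t^2)$. If $a$ has bounded real part and $y$ is real, then
\[
\e^{a+\ii y}=1+a+\tfrac12a^2+\tfrac16a^3+\ii y+\ii ay+O(|a|^4+y^2).
\]
With (B), these estimates give
\[
\sum_j\log\varphi_j=\tfrac12\ip{z}{z}+P_t(z)+O\big(L(1+|u|^4+t^2)\big).
\]
In this range, the error term is bounded and $|P_t(z)|\leq C(1+|u|)$. On exponentiating, we see that the left-hand side of (\ref{expand}) is at most $CL(1+t^2)(1+|u|)^6\e^{C|u|-|u|^2/2}$. \hfill$\Box$

\vspace{3mm}

\noindent\emph{Proof of Proposition \ref{height}.}
After rescaling, we may assume that $\Lambda$ has covolume one. By H\"older's inequality, we may also assume that $p>1/2$. Put
\[
\delta_0=\min\{2\omega_j-\omega_{j-i}-\omega_{j+i}:i\geq1,\ i\leq j\leq N-i\}>0.
\]

\emph{Step 1: a minimum principle.} For $g\in\mathrm{SL}_2(\R)$ and a unit vector $e\in\R^2$, put $\Xi_p(g)=\int_K|g\kappa e|^{-2p}\dd\kappa$. Then
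\[
\Xi_p(g)=\frac{1}{2\pi}\int_0^{2\pi}\big(\|g\|^2\cos^2\theta+\|g\|^{-2}\sin^2\theta\big)^{-p}\dd\theta.
\]
Thus $\Xi_1=1$, and $\Xi_p(g)$ is comparable to $\|g\|^{2p-2}$. By Jensen's inequality, $\Xi_p\leq1$ for $p\leq1$, and $\Xi_p(g)$ is strictly increasing in $p\geq1$ if $g\notin K$.

For a constant $s_0\geq4$, put $\sa=\sa_{s_0}$ and $\mathcal Pf(g)=\int_Kf(\sa\kappa g)\dd\kappa$. Rotation invariance gives $\mathcal P\Xi_p=\Xi_p(\sa)\Xi_p$. We also have
\begin{equation}\label{drift}
\|\sa\kappa g\|\geq s_0|\cos\theta|\,\|g\|,
\end{equation}
where $\theta$ is uniformly distributed when $\kappa$ is.

Suppose that $f$ is measurable and locally bounded, and that $\mathcal Pf\leq\Xi_q(\sa)f$. We claim that for all $s\geq1$,
\begin{equation}\label{minp}
\inf\{f(g)/\Xi_q(g):s\leq\|g\|\leq s_0s\}\leq f(I).
\end{equation}
Indeed, $f/\Xi_q$ is superharmonic for the Markov operator $F\mapsto\mathcal P(\Xi_qF)/\mathcal P\Xi_q$. Start the corresponding chain at $I$, and stop it when its norm first reaches $s$. By (\ref{drift}), each step doubles the norm with probability bounded below, so the stopping time is finite. Optional stopping gives (\ref{minp}).

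We shall apply this to the averages $\overline F(g)=\int_KF(g\kappa)\dd\kappa$ of positive functions that satisfy $F(hg)\leq C\|h\|^CF(g)$. This averaging commutes with $\mathcal P$. Moreover, $\overline F(g)$ and $\overline F(\sa_s)$ are comparable when $s\leq\|g\|\leq s_0s$.

\emph{Step 2: a gauge.} A non-zero element $x$ of $\mathrm{Sym}^\nu\R^2$, $\nu\geq1$, factorises over $\mathbb{C}$ as $x=\ell_1\cdots\ell_\nu$ with $\ell_i\in\mathbb{C}^2$. Put $[x]=\prod_i|\ell_i|$ and $[0]=0$. This is well defined and $K$-invariant, and by compactness it is comparable to a norm. For $\nu=0$, put $[x]=|x|$. In all cases, $\|g\|^{-\nu}[x]\leq[gx]\leq\|g\|^\nu[x]$.

For a unit vector $\ell\in\mathbb{C}^2$, we have $|g\ell|^2=|g\,\mathrm{Re}\,\ell|^2+|g\,\mathrm{Im}\,\ell|^2$. The convexity of $y\mapsto y^{-p}$ therefore gives $\int_K|g\kappa\ell|^{-2p}\dd\kappa\leq\Xi_p(g)$. By H\"older's inequality, for $\nu\geq1$,
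\begin{equation}\label{contr}
\int_K[\sa\kappa x]^{-2p/\nu}\dd\kappa\leq\Xi_p(\sa)[x]^{-2p/\nu}.
\end{equation}

Fix a decomposition of each $\bigwedge^j\R^N$ into irreducible components. If $x$ has components $x_c$ of degrees $\nu_c$, put
\[
[x]_s=\max_cs^{\nu_c}[x_c]\quad(s>0),\qquad[x]=[x]_1.
\]
For a primitive sublattice $\Gamma\subset\Lambda$, let $x_\Gamma$ be the exterior product of a basis. We normalise so that $[x_\Gamma]=1$ in ranks $0$ and $N$.

For $s\geq1$ we have $[\sa_s\kappa x]\leq[x]_s$. In the other direction, $|\sa_s\kappa\ell|$ is at least $s$ times the modulus of the first coordinate of $\kappa\ell$, and $\log|\cos\theta|$ is integrable. Hence $\int_K\log[\sa_s\kappa x]\dd\kappa\geq\log[x]_s-C$. Apply (\ref{submod}) to the lattice $\sa_s\kappa g\Lambda$, take logarithms and integrate over $\kappa$. This gives, for $s\geq1$,
\begin{equation}\label{subs}
[gx_{\Gamma\cap\Gamma'}]_s\,[gx_{\Gamma\vee\Gamma'}]_s\leq C\,[gx_\Gamma]_s\,[gx_{\Gamma'}]_s.
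\end{equation}

For $0<j<N$, define
\[
f_j(g)=\max\{[gx_\Gamma]^{-2/\omega_j}:\mathrm{rank}\,\Gamma=j\},\qquad F_p=1+\sum_jf_j^p.
\]
Then $F_p$ is comparable to $F_1^p$, and $\alpha(g\Lambda)^{2p/\omega}\leq CF_p(g)$. It therefore suffices to prove that $\overline{F_p}(\sa_s)\leq CE_p(s)$.

\emph{Step 3: the case $p<1$.} Choose $s_0$ so large that $\Xi_p(\sa)\leq1/(2N)$, and let $\epsilon>0$ be small. For $\Gamma$ of rank $j$, $0<j<N$, put
\[
\varsigma_\Gamma(g)=\sup\{s>0:[gx_\Gamma]_s\leq\epsilon^{\omega_j}\},\qquad V(g)=\max\big(1,\sup_\Gamma\varsigma_\Gamma(g)\big),
\]
with $\sup\emptyset=0$. We have $\varsigma_\Gamma(hg)\leq\|h\|\varsigma_\Gamma(g)$. Since $\alpha(\Lambda)\leq C$, we have $V=1$ on $K$ for small $\epsilon$. In particular, $V(g)\leq\|g\|$.

By the definition of $V$, every primitive $\Gamma$ of rank $j$, including the ranks $0$ and $N$, satisfies
\begin{equation}\label{floor}
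[gx_\Gamma]_{2V(g)}\geq\epsilon^{\omega_j}.
\end{equation}
It follows that $f_j\leq(2V/\epsilon)^2$, and so
\begin{equation}\label{FV}
F_1(g)\leq CV(g)^2\leq C\|g\|^2.
\end{equation}

If a component of $x_\Gamma$ of degree zero has modulus greater than $\epsilon^{\omega_j}$, then $\varsigma_\Gamma$ vanishes identically. Otherwise, $\varsigma_\Gamma(g)$ is the minimum of $(\epsilon^{\omega_j}/[gx_c])^{1/\nu_c}$ over the non-zero components $x_c$ of positive degree. In both cases, (\ref{contr}) gives $\mathcal P\varsigma_\Gamma^{2p}\leq\Xi_p(\sa)\varsigma_\Gamma^{2p}$.

Suppose that $s:=V(g)/(2s_0^2)\geq1$, and call $\Gamma$ \emph{active} if $\varsigma_\Gamma(g)>s$. An inactive $\Gamma$ has $\varsigma_\Gamma(\sa\kappa g)\leq s_0s$, whereas $V(\sa\kappa g)\geq2s_0s$. So only the active sublattices affect $V(\sa\kappa g)$.

If two distinct sublattices of rank $j$ were active, then (\ref{subs}) and (\ref{floor}) would give, for some $i\geq1$,
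\[
(4s_0^2)^{-2\omega}\,\epsilon^{\omega_{j-i}+\omega_{j+i}}\leq C\epsilon^{2\omega_j}.
\]
This is false for small $\epsilon$, because $\delta_0>0$. There are thus fewer than $N$ active sublattices, and $\mathcal PV^{2p}(g)\leq\frac12V(g)^{2p}$. If instead $V(g)<2s_0^2$, then $\mathcal PV^{2p}(g)$ is bounded. Hence $\mathcal PV^{2p}\leq\frac12V^{2p}+C_1$ everywhere.

Choose $q\in(p,1)$ with $\Xi_q(\sa)=\frac12$, and apply (\ref{minp}) to $f=\overline{V^{2p}}-2C_1$. As $\Xi_q\leq1$, we obtain $\overline{V^{2p}}(\sa_s)\leq C$. By (\ref{FV}), $\overline{F_p}\leq C$.

\emph{Step 4: the case $p\geq1$.} Take $s_0=4$ and $\delta=\min(\frac14,\delta_0/(2\omega))$. We claim that
\begin{equation}\label{system}
\mathcal PF_p\leq\Xi_p(\sa)F_p+CF_p^{1-\delta}.
\end{equation}
First, every non-zero $x\in\bigwedge^j\R^N$ satisfies
\[
\int_K[\sa\kappa x]^{-2p/\omega_j}\dd\kappa\leq\Xi_p(\sa)[x]^{-2p/\omega_j}.
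\]
To see this, apply (\ref{contr}) and Jensen's inequality to the largest component of $x$, using $\nu_c\leq\omega_j$ and $\Xi_p(\sa)\geq1$. A component of degree zero is invariant, so that case is immediate.

Fix $g$ and $j$, and let $\Gamma$ attain the maximum in $f_j(g)$. Suppose that every other primitive $\Gamma'$ of rank $j$ has $[gx_{\Gamma'}]>s_0^{2\omega}[gx_\Gamma]$. Then $\Gamma$ also attains the maximum at every point $\sa\kappa g$, and so $\mathcal Pf_j^p(g)\leq\Xi_p(\sa)f_j(g)^p$. Otherwise, (\ref{subs}) with $s=1$ gives, for some $i\geq1$,
\[
f_j(g)^{\omega_j}=[gx_\Gamma]^{-2}\leq CF_1(g)^{(\omega_{j-i}+\omega_{j+i})/2}.
\]
In this case $\mathcal Pf_j^p(g)\leq Cf_j(g)^p\leq CF_p(g)^{1-\delta}$. Summing over $j$ proves (\ref{system}).

Let $p=1$. Step 3, applied with exponent $1-\delta$, turns (\ref{system}) into $\mathcal P\overline{F_1}\leq\overline{F_1}+C$. Averaging the logarithm of (\ref{drift}) shows that $\mathcal P$ increases $\log\|g\|$ by at least $\log2$. Thus $f=\overline{F_1}-C'\log\|\cdot\|$ satisfies $\mathcal Pf\leq f$ for large $C'$. Now (\ref{minp}) with $q=1$ gives $\overline{F_1}(\sa_s)\leq C\log2s$.

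Finally, let $p>1$. By (\ref{FV}) and the case $p=1$,
\[
\overline{F_p^{1-\delta}}(g)\leq C\|g\|^{2\max(0,\,p(1-\delta)-1)}\log(2\|g\|)\leq C\,\Xi_q(g)
\]
for some $q\in(1,p)$. Since $\Xi_q(\sa)<\Xi_p(\sa)$, (\ref{system}) shows that $f=\overline{F_p}+C'\Xi_q$ satisfies $\mathcal Pf\leq\Xi_p(\sa)f$ for large $C'$. By (\ref{minp}), $\overline{F_p}(\sa_s)\leq Cs^{2p-2}$. \hfill$\Box$

\vspace{3mm}

\noindent\emph{Proof of Corollary \ref{cone}.}
It suffices to prove the bound $CX(\Delta+\sqrt\Delta\log2X)$ for $1\leq\Delta\leq X^2$. The points with $|k|\leq C\sqrt\Delta$ number $O(\Delta^{3/2})=O(X\Delta)$. This settles the definite case.

In the indefinite case, a linear change of variables identifies $\R^3$ with the symmetric $2\times2$ matrices, and $Q^*$ with $\pm\det$. The group acts by $k\mapsto gkg^{\mathsf T}$. Let $s\geq1$, and suppose that $s^2\sqrt\Delta\leq|k|\leq2s^2\sqrt\Delta$ and $|\det k|\leq\Delta$. The eigenvalues of $k$ are then $O(s^{-2}\sqrt\Delta)$ and $O(s^2\sqrt\Delta)$. Let $\kappa$ lie within angle $s^{-2}$ of a rotation that diagonalises $k$ with the smaller eigenvalue first. Then the image of $k$ under $\sa_s\kappa$ has norm at most $C\sqrt\Delta$.

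By (\ref{count}) and Proposition \ref{height} with $p=1$ and $\omega=2$, the number of such $k\in\Lambda_B$ is at most
\[
Cs^2\int_K\big(\Delta^{3/2}+\Delta\,\alpha(\sa_s\kappa\Lambda_B)\big)\dd\kappa\leq Cs^2\big(\Delta^{3/2}+\Delta\log2s\big).
\]
Summing over dyadic values $s^2\leq CX/\sqrt\Delta$ completes the proof. \hfill$\Box$

\appendix

\section{Standard facts on lattices and integrals}\label{app}

A sublattice $\Gamma$ of a lattice $\Lambda\subset\R^N$ is \emph{primitive} if it is the intersection of $\Lambda$ with a linear subspace. Its covolume is the Euclidean norm of $x_\Gamma$. Let $\Gamma\vee\Gamma'$ be the smallest primitive sublattice containing $\Gamma$ and $\Gamma'$. For primitive $\Gamma$ and $\Gamma'$ (\cite{emm}, Section 5),
\begin{equation}\label{submod}
|x_{\Gamma\cap\Gamma'}|\,|x_{\Gamma\vee\Gamma'}|\leq|x_\Gamma|\,|x_{\Gamma'}|.
\end{equation}
Minkowski's theorems \cite{cassels} give $\alpha_j(\Lambda)\leq C_N\lambda^{-j}$, where $\lambda$ is the length of a shortest non-zero vector of $\Lambda$. They also give
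\begin{equation}\label{count}
\#\{x\in\Lambda:|x|\leq X\}\leq C_N\sum_{j=0}^NX^j\alpha_j(\Lambda).
\end{equation}

For a probability measure $\Pi$, a measure $\mu$ and positive functions $f_B$, the integral form of H\"older's inequality states that
\begin{equation}\label{holder}
\int\exp\Big(\int\log f_B\,\Pi(\mathrm{d}B)\Big)\dd\mu\leq\exp\int\log\Big(\int f_B\dd\mu\Big)\,\Pi(\mathrm{d}B).
\end{equation}

If $\Phi$ is real and smooth on an interval $I$ and $\Phi'$ is monotone, then van der Corput's lemma (\cite{stein}, Chapter VIII) gives, with an absolute constant $C$,
\begin{equation}\label{vdc}
\bigg|\int_I\e^{\ii\Phi(t)}\dd t\bigg|\leq C\min\Big\{\big(\inf_I|\Phi'|\big)^{-1},\ \big(\inf_I|\Phi''|\big)^{-1/2}\Big\}.
\end{equation}

\end{document}
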